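# Sharp mixing times for random walk on supercritical dynamical percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that random walk on dynamical percolation on $\mathbb Z_n^d$, with refresh rate $\mu$, mixes in time $O(n^2+1/\mu)$ for every $p>p_c$. This proves a conjecture of Peres, Stauffer and Steif. The bound is quenched and holds from every starting point and every initial configuration. We also show that the quenched walk mixes from all starting points simultaneously, even in $L^\infty$, in time $O(n^2+\mu^{-1}\log n)$. Both orders are sharp.

## 1. Introduction

Fix $d\ge2$ and $p\in(p_c(\mathbb Z^d),1)$, and let $\mu\in(0,1]$. Each edge of the torus $V=\mathbb Z_n^d$ refreshes at rate $\mu$, becoming open with probability $p$. The configuration at time $t$ is $\eta_t$. The walk $X$ crosses each adjacent open edge at rate $1/(2d)$.

Given the environment $\eta=(\eta_t)_{t\ge0}$, let $P_{s,t}$ be the transition matrices of the walk and $\mathbf P_x$ its law. These matrices are doubly stochastic. We write $\mathbb P_{x,\eta_0}$ for the joint law of walk and environment, and $\pi$ for the uniform measure on $V$. Set
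$$t_{\rm mix}(\varepsilon,\eta)=\inf\{t:\max_x\|P_{0,t}(x,\cdot)-\pi\|_{\rm TV}\le\varepsilon\},\qquad \tau=n^2+\frac1\mu,\qquad \tau_*=n^2+\frac{\log n}\mu .$$
Constants $c,C,n_0$ depend only on $d$ and $p$, and we assume $n\ge n_0$ throughout.

### Previous results

Peres, Stauffer and Steif [10] proved that the annealed $\varepsilon$-mixing time of the walk in a stationary environment is at least of order $\tau$ when $\varepsilon<1-\theta(p)$. They conjectured that $\tau$ is the correct order.

The main theorem of Peres, Sousi and Steif [9] assumes $\theta(p)>1/2$ and gives, for a large exponent $a$,
$$\sup_{\eta_0}\mathbb P_{\eta_0}\big(t_{\rm mix}(n^{-3d},\eta)\ge(\log n)^a\,\tau\big)\le n^{-d}.\tag{1}$$
For general $p>p_c$ they bound exit times and a mixing time defined by randomised stopping rules, again with polylogarithmic losses.

Hermon and Sousi [6] proved, for all $p$, an annealed bound $O(n^2/\mu)$ and a quenched bound $O(n^2\mu^{-1}\log n)$. Gu, Jiang, Peres, Shi, Wu and Yang [4] proved a linear lower bound on the mean squared displacement on $\mathbb Z^d$, uniform in $\mu$, for $p>p_c$. I know of no better upper bounds on the mixing time.

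### New results

**Theorem 1.** For every $p\in(p_c,1)$ and $t\ge0$,
$$D(t):=\max_{x,\eta_0}\ \mathbb E_{\eta_0}\|P_{0,t}(x,\cdot)-\pi\|_{\rm TV}\le 2e^{-ct/\tau}.$$

**Theorem 2.** For all $\varepsilon,\alpha>0$ there is $K=K(d,p,\varepsilon,\alpha)$ such that, for every $\eta_0$, with probability at least $1-n^{-\alpha}$,
$$\max_{x,y}|n^dP_{0,t}(x,y)-1|\le\varepsilon\qquad\text{for all }t\ge K\tau_*.$$

**Corollary 3.** For every $p\in(p_c,1)$ the following hold.

(a) The bound (1) holds with $C\log n$ in place of $(\log n)^a$. It fails with $o(\log n)$.

(b) The annealed $\varepsilon$-mixing time of the walk is $\Theta(\tau)$. This holds in a stationary environment for fixed $\varepsilon<1-\theta(p)$, and for the worst $\eta_0$ for fixed $\varepsilon\le1/4$.

(c) In a stationary environment, $c\tau_*\le t_{\rm mix}(1/4,\eta)\le C\tau_*$ with probability tending to one.

(d) The Markov chain $(X_t,\eta_t)$ has mixing time $\Theta(\tau_*)$.

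(e) On $\mathbb Z^d$, the expected exit time from a ball of radius $r$ is at most $C(r^2+1/\mu)$, for every $\eta_0$.

### Method

We do not use evolving sets. Two deterministic lemmas show that the walk mixes if it spends a positive fraction of its time in a giant cluster, and if two independent walks are often in that cluster together. A Feynman–Kac estimate verifies these conditions from a uniform start, which suffices for Theorem 2.

Theorem 1 also requires showing that no initial configuration can steer the walk into rare traps. We prove this by a downward induction on scales in Section 5.

## 2. Percolation input

Fix $q\in(p_c,p)$ and write $\theta=\theta(q)$. Let $\mathcal C_\xi(x)$ be the cluster of $x$ in a configuration $\xi$, and $B(x,r)$ the $\ell^\infty$ ball. We use four known facts about $q$-percolation.

* **(P1)** ([2, §7.4], [8].) With probability tending to one as $\ell\to\infty$, the largest cluster $\mathcal C$ of $[-\ell,\ell]^d$ has at least $\frac23\theta(2\ell+1)^d$ vertices, and all other clusters have diameter at most $\log^2\ell$.
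* **(P2)** ([11, Corollary 1.4].) With probability tending to one, every connected $S\subset\mathcal C$ with $C(\log\ell)^{d/(d-1)}\le|S|\le|\mathcal C|/2$ has at least $c|S|^{1-1/d}$ open boundary edges in $\mathcal C$.
* **(P3)** ([2, Theorems 8.18 and 8.21].) On $\mathbb Z^d$, $\mathbb P(k\le|\mathcal C(0)|<\infty)\le Ce^{-ck^{1/d}}$.
* **(P4)** ([3], [2, Chapter 7].) In a half-space, a boundary vertex lies in an infinite cluster with positive probability.

Define the Dirichlet form
$$\mathcal E_\xi(g)=\frac1{2d\,n^d}\sum_{\{x,y\}\text{ open in }\xi}|g(x)-g(y)|^2.$$
We consider the following inequalities for $[0,1]$-valued weights $w(x)$ and $w(x,y)$:
$$\pi(wg^2)\le C_0n^2\,\pi(g\ne0)^{1/d}\,\mathcal E_\xi(g)\quad\text{whenever }\pi(g\ne0)\le\theta/4,\tag{2}$$
$$\sum_{x,y}\pi(x)\pi(y)w(x,y)(g(x)-g(y))^2\le C_0n^2\,\mathcal E_\xi(g)\quad\text{for all }g.\tag{3}$$

**Lemma 4.** Let $\omega$ be $q$-percolation on $V$ and $G(\omega)=\{x:|\mathcal C_\omega(x)|\ge\sqrt n\}$. There is $C_0$ such that, with probability tending to one, (2) and (3) hold for $\xi=\omega$ with the weights $1_G(x)$ and $1_G(x)1_G(y)$.

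*Proof.* Consider the $2^d$ boxes of radius $\lfloor(n-1)/2\rfloor$ centred at the points of $\{0,\lfloor n/2\rfloor\}^d$, viewed as subgraphs of the torus. Assume (P1) and (P2) in each box, and let $G_i$ be their largest clusters. Then $G_i\subset G$ and $|G_i|\ge\theta n^d/2$.

A vertex of $G$ lying in the $i$th box, at distance more than $2\log^2n$ from its boundary, belongs to $G_i$. Hence $G=\bigcup G_i$ and $|G\setminus G_i|=o(n^d)$. In particular $|\bigcap G_i|\ge\theta n^d/3$.

Every nonempty $S\subset G_i$ with $|S|\le|G_i|/2$ has at least $c|S|n^{-1}\pi(S)^{-1/(2d)}$ open boundary edges in $G_i$. For connected sets covered by (P2) this is immediate. For smaller connected sets, one boundary edge suffices, because $n^{-1}\pi(S)^{-1/(2d)}\le n^{-1/2}$. For general sets, sum over components.

Cheeger's inequality and its Dirichlet version now give (3) and (2) on each $G_i$. Summing over $i$ gives (2) on $G$. For (3), use
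$$(g(x)-g(y))^2\le2(g(x)-g(z))^2+2(g(z)-g(y))^2$$
and average over $z\in\bigcap G_i$. ∎

Put $G^*(\omega)=G(\omega)$ when the two inequalities of Lemma 4 hold, and $G^*(\omega)=\emptyset$ otherwise. The event $\{x\in G\}$ is increasing, and has probability at least $\theta$ by comparison with $\mathbb Z^d$. By Harris' inequality, $\mathbb P(x,y\in G^*)\ge a_0:=\theta^2/2$ for all $x,y$.

**The weights.** Given $\eta_0$, the law $\nu_t$ of $\eta_t$ is a product measure with parameters
$$p_e(t)=p(1-e^{-\mu t})+\eta_0(e)e^{-\mu t}.$$
Choose $\kappa$ with $p(1-e^{-\kappa})=q$, and put $t_0=\kappa/\mu$.

For $t\ge t_0$, the *thinning* $\omega$ of a configuration $\xi$ keeps each open edge $e$ independently with probability $q/p_e(t)$. If $\xi\sim\nu_t$, then $\omega$ is $q$-percolation. Define
$$w_t(x,\xi)=\mathbb P(x\in G^*(\omega)\mid\xi),\qquad w_t(x,y,\xi)=\mathbb P(x,y\in G^*(\omega)\mid\xi),$$
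and set $w_t=0$ for $t<t_0$.

Since $\mathcal E_\omega\le\mathcal E_\xi$, these weights satisfy (2) and (3) for **every** $\xi$. For $t\ge t_0$, their $\nu_t$-means are at least $a_0$ for all $x,y$.

## 3. Occupation, spreading and contraction

Let $j\in\{1,2\}$. Let $\vec X$ consist of $j$ walks that start uniformly and are independent given the environment. Then $(\vec X_t,\eta_t)$ is a Markov chain whose law at time $t$ is $\pi^j\otimes\nu_t$. Put $b=a_0/12$.

**Lemma 5 (occupation).** Let $s\ge t_0$, $B\subset V^j$ and $W=\int_s^{s+T}w_t(\vec X_t,\eta_t)\,dt$. Then
$$\mathbb P(W<bT,\ \vec X_s\in B,\ \vec X_{s+T}\in B)\le\pi^j(B)\,e^{-b\mu T}.$$

*Proof.* Let
$$H_t(\vec x,\xi)=\mathbb E\Big[e^{-\mu\int_t^{s+T}w_u(\vec X_u,\eta_u)du}\,1_B(\vec X_{s+T})\ \Big|\ \vec X_t=\vec x,\ \eta_t=\xi\Big].$$
With all functions evaluated at $(\vec X_t,\eta_t)$, the backward equation gives
$$\frac d{dt}\mathbb EH_t^2=\mathbb E[2\mu w_tH_t^2+\Gamma(H_t)].$$
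Here $\Gamma(H)$ is the sum, over possible jumps, of the jump rate times the squared increment of $H$.

Fix $\vec x$ and discard the jumps of the walks. Under $\nu_t$, edge $e$ flips at mean rate
$$\mu[p(1-p_e)+(1-p)p_e]\ge\mu p_e(1-p_e).$$
The Efron–Stein inequality therefore gives $\nu_t(\Gamma(H))\ge\mu\operatorname{Var}_{\nu_t}H$. Also
$$a_0\nu_t(H)^2\le\nu_t(w_t)\nu_t(H)^2\le2\nu_t(w_tH^2)+2\operatorname{Var}_{\nu_t}H.$$
Together these yield $\frac d{dt}\mathbb EH_t^2\ge\frac13a_0\mu\,\mathbb EH_t^2$, so $\mathbb EH_s^2\le\pi^j(B)e^{-4b\mu T}$. By Cauchy–Schwarz, $\mathbb E[1_BH_s]\le\pi^j(B)e^{-2b\mu T}$. Markov's inequality finishes the proof. ∎

The next two lemmas concern a fixed environment on $[0,T]$, where $T\ge n^2$. Densities are taken with respect to $\pi$.

**Lemma 6 (spreading).** Suppose that the weights $w_t(\cdot)$ satisfy (2) for $\xi=\eta_t$. Let $W=\int_0^Tw_t(X_t)dt$ and $f_t=n^dP_{0,t}(x,\cdot)$. For $b'>0$ and $M\ge(8/\theta)^2$,
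$$\pi((f_T-M)_+)\le\mathbf P_x(W<b'T)+2\exp(-cb'M^{1/(2d)}).$$

*Proof.* We begin with a truncation estimate of De Giorgi–Stampacchia type. Let $g_t$ be the density of a walk started at any vertex at any time $s\le T$. For $m\ge4/\theta$, put $\phi(v)=\min((v-m)_+,m)$ and $\Phi(v)=\int_0^v\phi\le mv$. Since $\phi$ is nondecreasing and 1-Lipschitz,
$$-\frac d{dt}\pi(\Phi(g_t))=\mathcal E_{\eta_t}(g_t,\phi(g_t))\ge\mathcal E_{\eta_t}(\phi(g_t)).$$
Thus $\int_s^T\mathcal E_{\eta_t}(\phi(g_t))dt\le m$. As $\pi(g_t>m)\le1/m$, inequality (2) gives
$$\int_s^T\pi(w_tg_t1_{\{2m\le g_t<4m\}})\,dt\le\frac4m\int_s^T\pi(w_t\phi(g_t)^2)\,dt\le Cn^2m^{-1/d}.$$
Summing over $m,2m,4m,\dots$ gives the same bound for the set $\{g_t\ge2m\}$.

Let $B_t=\{f_t\ge M\}$, so that $\pi(B_t)\le1/M$. Taking $2m=\sqrt M$, we get
$$\int_s^T\pi(w_tg_t1_{B_t})\,dt\le Cn^2M^{-1/(2d)}+TM^{-1/2}\le\lambda:=CTM^{-1/(2d)}.$$
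This holds for every starting time and vertex. By the Markov property (Khas'minskii's argument), the variable $W'=\int_0^Tw_t(X_t)1_{B_t}(X_t)dt$ satisfies $\mathbf E_x(W')^k\le k!\lambda^k$. Hence $\mathbf E_xe^{W'/(2\lambda)}\le2$, and
$$\mathbf P_x(X_t\in B_t\text{ for all }t\le T)\le\mathbf P_x(W<b'T)+2e^{-b'T/(2\lambda)}.$$

It remains to show that the left side is at least $\pi((f_T-M)_+)$. Take $0=u_0<\dots<u_k=T$. Let $\tilde f_i$ be the density of $X_{u_i}$ restricted to the event that $X_{u_l}\in B_{u_l}$ for all $l\le i$. The transition matrices preserve order and constants, so induction gives $\tilde f_i\ge(f_{u_i}-M)_+$. Now refine along dyadic partitions and use the right-continuity of $f_t(X_t)$. ∎

**Lemma 7 (contraction).** Suppose that the weights $w_t(\cdot,\cdot)$ satisfy (3) for $\xi=\eta_t$. Let $X,X'$ be independent walks with uniform starting points, and let $\beta=\mathbf P(\int_0^Tw_t(X_t,X_t')dt<bT)$. There is $\rho=\rho(d,p)<1$ such that, for all $g$,
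$$\operatorname{Var}_\pi(P_{0,T}g)\le\rho\operatorname{Var}_\pi g+2\beta\|g\|_\infty^2.$$

*Proof.* Let $h_t=P_{t,T}g$ and
$$\Delta=\operatorname{Var}_\pi g-\operatorname{Var}_\pi h_0=2\int_0^T\mathcal E_{\eta_t}(h_t)\,dt.$$
The process $Z_t=h_t(X_t)-h_t(X_t')$ is a martingale with $\mathbf EZ_t^2=2\operatorname{Var}_\pi h_t$. In particular $\mathbf E(Z_t-Z_0)^2\le2\Delta$. By (3),
$$\mathbf E\Big[Z_0^2\int_0^Tw_t(X_t,X_t')dt\Big]\le2\int_0^T\mathbf E[w_t(X_t,X_t')Z_t^2]\,dt+4T\Delta\le(C_0+4)T\Delta.$$
Hence $2\operatorname{Var}_\pi h_0\le(C_0+4)\Delta/b+4\beta\|g\|_\infty^2$. Substitute the definition of $\Delta$ and rearrange. ∎

Let $Q$ be the transition matrix over $k$ consecutive intervals of length $T$, with corresponding probabilities $\beta_1,\dots,\beta_k$. Iterating Lemma 7 gives
$$\operatorname{Var}_\pi(Qg)\le\rho^k\operatorname{Var}_\pi g+2\|g\|_\infty^2\sum_{i=1}^k\beta_i.\tag{4}$$
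If the intervals lie after $t_0$ and we use the weights of Section 2, then $\mathbb E\beta_i\le e^{-b\mu T}$ by Lemma 5.

## 4. Proofs of the theorems

### Proof of Theorem 2

Take $k+2$ consecutive intervals of length $T=K'\tau_*$, starting at $t_0$ and numbered $0,\dots,k+1$. Define $Q$ and $\beta_1,\dots,\beta_k$ on the middle intervals as above. Let $\beta_0,\beta_{k+1}$ be the analogous quenched probabilities for one uniformly started walk on the first and last intervals.

If $K'$ is large in terms of $k$ and $\alpha$, then Lemma 5 and Markov's inequality show that, with probability at least $1-n^{-\alpha}$, every $\beta_i$ is at most $\rho^kn^{-2d}/k$. Assume this.

Let $f$ be $n^d$ times row $x$ of the transition matrix of the first interval. Starting at $x$ instead of uniformly multiplies probabilities by at most $n^d$. So Lemma 6 gives
$$\pi(f^2)=2\int_0^{n^d}\pi((f-M)_+)\,dM\le C+2n^{2d}\beta_0\le C.$$

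Let $g$ be $n^d$ times column $y$ of the transition matrix of the last interval. The time reversal of a uniformly started walk is a uniformly started walk in the reversed environment, with the same occupation integral. So the same argument gives $\pi(g^2)\le C$.

By (4) and $\|g\|_\infty\le n^d$,
$$|n^dP_{t_0,t_0+(k+2)T}(x,y)-1|=|\pi(f\,(Qg-1))|\le C\rho^{k/2}.$$
Choose $k$ so that this is at most $\varepsilon$. The bound is preserved under multiplication on either side by doubly stochastic matrices. ∎

### Proof of Theorem 1

We need the following proposition, proved in Sections 5 and 6.

**Proposition 8.** There are $m,c_1>0$, depending only on $d,p$, such that for $\mu\le1/n$ and all $x,\eta_0$,
$$\mathbb E_{x,\eta_0}\int_0^{m/\mu}w_t(X_t,\eta_t)\,dt\ge c_1/\mu.$$

Let $T=K\tau$ with $K\ge\max(1,2\kappa)$. We first find a constant $b'>0$, and weights on $[0,T]$ that depend only on the environment and satisfy (2), whose occupation integral $W$ obeys
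$$\mathbb P_{x,\eta_0}(W<b'T)\to0\quad\text{as }K\to\infty,\text{ uniformly in }n,\mu,x,\eta_0.\tag{5}$$

If $\mu>1/n$, use the weights $w_t$. Lemma 5 on $[t_0,T]$ gives $\mathbb P_{x,\eta_0}(W<bT/2)\le n^de^{-bKn/2}$.

If $\mu\le1/n$, divide time into blocks of length $m/\mu$. On each block, construct the weights afresh from the configuration at its left endpoint. Each full block contributes at most $m/\mu$ to $W$, with conditional mean at least $c_1/\mu$. There are at least $\lfloor K/m\rfloor$ full blocks, so Azuma's inequality gives (5).

Now let $f=n^dP_{0,T}(x,\cdot)$ and $Q=P_{T,(k+1)T}$. Write $f=\min(f,M)+(f-M)_+$, and note that $\pi(\min(f,M)^2)\le M$. For $U\subset V$,
$$|P_{0,(k+1)T}(x,U)-\pi(U)|\le\pi((f-M)_+)+\sqrt{M\operatorname{Var}_\pi(Q1_U)}.$$
Apply Lemma 6 and (4), maximise over $U$, and take expectations:
$$D((k+1)T)\le\max_{x,\eta_0}\mathbb P_{x,\eta_0}(W<b'T)+2e^{-cb'M^{1/(2d)}}+\sqrt{M(\rho^k+2ke^{-bK})}.$$
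Choose $M$, then $k$, then $K$ large. This gives $D(C\tau)\le1/4$.

Finally,
$$P_{0,s+t}(x,\cdot)-\pi=\sum_y\big(P_{0,s}(x,y)-\pi(y)\big)\big(P_{s,s+t}(y,\cdot)-\pi\big).$$
Conditioning on the environment up to time $s$ gives $D(s+t)\le2D(s)D(t)$. Since $D$ is nonincreasing, the theorem follows. ∎

## 5. The walk does not find rare places

In this section and the next we assume $\mu\le1/n$ and **measure time in units of $1/\mu$**. Edges then refresh at rate one, $t_0=\kappa$, and the walk crosses open edges at rate at least $n/(2d)$.

Fix the initial state $(x_0,\eta_0)$ and let $Y_t=|\mathcal C_{\eta_t}(X_t)|$. Write $\xi^e$ for $\xi$ with the edge $e$ closed.

### Three elementary facts

**(F1) Displacement.** While $Y<N$, edges touching the walker's cluster refresh at total rate at most $2dN$. Except with probability $2dr/N$, there are fewer than $N^2$ such refreshes during $[0,r]$. In that case the walk moves a distance less than $N^3$ on every subinterval of $[0,r]$ throughout which $Y<N$.

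**(F2) Crossing rates.** For an integer $s$, let
$$\mathrm{Piv}_s(x,\xi)=\{e:|\mathcal C_{\xi^e}(x)|<s\le|\mathcal C_\xi(x)|\}.$$
This set is determined by the edges in $B(x,s)$. It has fewer than $s$ elements, since it lies in every open tree on $s$ vertices containing $x$. The process $Y$ passes from $[s,\infty)$ to $[1,s)$ at rate $(1-p)|\mathrm{Piv}_s(X_t,\eta_t)|\le s$. It passes in the opposite direction at rate at most $2ds$.

**(F3) Local equilibrium.** Fix the environment. Put $\varphi_t=P_{0,t}(x_0,\cdot)$ and
$$I_t=\sum_{\{y,z\}\text{ open in }\eta_t}\big(\sqrt{\varphi_t(y)}-\sqrt{\varphi_t(z)}\big)^2.$$
The entropy of $\varphi_t$ lies in $[0,d\log n]$. It increases at rate at least $2nI_t/d$, because $(u-v)\log(u/v)\ge4(\sqrt u-\sqrt v)^2$. Hence $\int_0^\infty I_t\,dt\le n^{-1/2}$.

Suppose each $y$ in a set $S$ is assigned a probability measure $\lambda_y$, supported on vertices joined to $y$ by $\eta_t$-open paths of length at most $\ell$. Then
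$$\varphi_t(S)\le2\sum_z\varphi_t(z)\sum_{y\in S}\lambda_y(z)+C\ell^{d+1}I_t.\tag{6}$$
To see this, use $\varphi_t(y)\le2\varphi_t(z)+2(\sqrt{\varphi_t(y)}-\sqrt{\varphi_t(z)})^2$ and Cauchy–Schwarz along the paths. Each edge is used by at most $C\ell^d$ vertices $y$.

### Many pivotal edges are unlikely

Let $\Pi_N(x,\xi)=\sum_{s\le N}|\mathrm{Piv}_s(x,\xi)|$, so that $\Pi_N\le N^2$. The first-moment step in the next lemma is the exploration argument of [1] and [7]. Related estimates on "skinny" clusters appear in [5].

**Lemma 9.** Let $N$ be large and let $\nu$ be a product measure with every $p_e\le1-N^{-0.1}$. Then $\nu(\Pi_N(x,\cdot)>N^{1.9})\le\exp(-N^{0.1})$.

*Proof.* If $x\leftrightarrow z$, let $J(x,z)$ count the open edges $e$ whose closure separates $x$ from $z$ and leaves $|\mathcal C_{\xi^e}(x)|\le N$. Otherwise put $J(x,z)=0$.

Choose a connected subset $U_0\ni x$ of $\mathcal C_\xi(x)$ of size $\min(N,|\mathcal C_\xi(x)|)$. Then
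$$\Pi_N=\sum_e\big(|U_0|-|\mathcal C_{\xi^e}(x)|\big)_+\le\sum_{z\in U_0}J(x,z).$$
So it suffices to bound $\nu(J(x,z)>N^{0.9})$ for $z\in B(x,N)$.

*First moment.* Work in any subgraph of the torus. Explore the cluster of a vertex $y$ one edge at a time, stopping after at most $2dN$ queries. Every edge $e$ counted by $J(y,z)$ is queried: until it is, the exploration stays in $\mathcal C_{\xi^e}(y)$, which touches at most $2dN$ edges.

Let $Z$ be the sum of $\xi(e)-p_e$ over the queried edges. Whether $e$ is queried does not depend on $\xi(e)$. Hence
$$\nu(Z1_{y\leftrightarrow z})=\sum_e(1-p_e)\,\nu(e\text{ is queried, open, and pivotal for }y\leftrightarrow z)\ge N^{-0.1}\nu(J(y,z)).$$
By Azuma's inequality, the left side is at most $N^{0.6}\nu(y\leftrightarrow z)+2dNe^{-N^{0.2}/(4d)}$. With $k=\lceil2N^{0.7}\rceil$, Markov's inequality gives
$$\nu(J(y,z)\ge k)\le\tfrac12\nu(y\leftrightarrow z)+e^{-cN^{0.2}}.\tag{7}$$

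*Iteration.* The edges separating $x$ from $z$ are linearly ordered, and their $x$-sides increase in this order. Decompose $\{J(x,z)\ge j\}$ according to the $j$th such edge $e=(u,y)$ and its $x$-side $U$. Here $x,u\in U$, while $y,z\notin U$ and $|U|\le N$. Each piece has the form
$$F(U,e)\cap\{y\leftrightarrow z\text{ in }V\setminus U\}.$$
The event $F(U,e)$ says that $e$ is open, that $\mathcal C_{\xi^e}(x)=U$, and that exactly $j-1$ edges separate $x$ from $u$. It depends only on edges touching $U$.

On this piece, $J(x,z)\ge j+k$ implies $J(y,z)\ge k$ in $V\setminus U$. For fixed $e$ the events $F(U,e)$ are disjoint, and there are at most $CN^d$ possible edges $e$. So (7) gives
$$\nu(J(x,z)\ge j+k)\le\tfrac12\nu(J(x,z)\ge j)+CN^de^{-cN^{0.2}}.$$
Iterate $\lfloor N^{0.2}/3\rfloor$ times from $j=1$, and take a union bound over $z$. ∎

### The induction on scales

Call a family of sets of configurations $(E_{t,x})_{0\le t\le r,\,x\in V}$, measurable in $t$, **$r$-rare** if each $E_{t,x}$ is determined by the edges in $B(x,r)$ and $\nu_t(E_{t,x})\le r^{-A}$. The exponent $A=A(d)$ is fixed in the next proof.

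**Proposition 10.** There is $r_0=r_0(d,p)$ such that, for every power of two $r\ge r_0$ and every $r$-rare family,
$$\int_0^r\mathbb P(\eta_t\in E_{t,X_t})\,dt\le\frac1r.$$

*Proof.* Set
$$v=r^{d+1},\qquad N_1=r^{20(d+5)},\qquad N_2=N_1^{3d+5},\qquad R=N_2^4,$$
and define $A$ by $r^{A-2}=R^{2d^2}$.

If $r^{A-2}\ge n^d$, a union bound over $x$ proves the claim. We proceed by downward induction. Thus we may assume that $n\ge R^{2d}$ and that the claim holds at all larger powers of two.

**Step 1: reduction to sparse sets.** Let $S_t=\{x:\eta_t\in E_{t,x}\}$. If $|S_t\cap B(x,R)|>v$, then this set contains at least $r/5^d$ points at mutual distances greater than $2r$. By independence, this has probability at most
$$\big((2R+1)^dr^{-A}\big)^{r/5^d}\le2^{-r/5^d}\le(2R)^{-A}.$$
These events, taken to be empty for $t>r$, therefore form a $2R$-rare family. Put
$$S_t^*=\{x\in S_t:|S_t\cap B(x,R)|\le v\}.$$
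By the induction hypothesis, it suffices to prove
$$\int_0^r\mathbb P(X_t\in S_t^*)\,dt\le Cr^{-2}.\tag{8}$$
The set $S_t^*$ is a function of $\eta_t$. Every ball of radius $R/2$ contains at most $v$ of its points.

**Step 2: large clusters.** Let $S_t^+$ be the $N_1^3$-neighbourhood of $S_t^*$. It has at most $CvN_1^{3d}$ points in any ball of radius $N_2$.

Fix the environment and a time $u$. For each $y\in S_t^+$ with $|\mathcal C_{\eta_u}(y)|\ge N_2$, let $\lambda_y$ be uniform on an $\eta_u$-connected set of $N_2$ vertices containing $y$. By (6), for all $t,u\le r$,
$$\mathbf P_{x_0}(Y_u\ge N_2,\ X_u\in S_t^+)\le\gamma_u:=\frac{CvN_1^{3d}}{N_2}+CN_2^{d+1}I_u,\qquad\int_0^r\gamma_u\,du\le CN_1^{-4}.\tag{9}$$

**Step 3: levels that are seldom crossed.** Let $N=2^iN_1$, where $0\le i\le j$ and $2^jN_1=2N_2$. For $t\ge N^{-0.05}$ we have $1-p_e(t)\ge N^{-0.1}$. By Lemma 9, the events $\{\Pi_N(x,\cdot)>N^{1.9}\}$, taken to be empty at earlier times, form an $N$-rare family. The induction hypothesis gives
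$$\mathbb E\int_0^r\Pi_N(X_t,\eta_t)\,dt\le rN^{1.9}+N^2(N^{-0.05}+N^{-1})\le3rN^{1.95}.$$
By (F2) and averaging, there is a deterministic integer $s_i\in(N/2,N]$ whose expected number of downcrossings by $Y$ during $[0,r]$ is at most $6rN^{0.95}$. Note that $s_0\le N_1$ and $N_2<s_j\le2N_2$.

For $1\le i\le j$, call $[s_{i-1},s_i)$ *band $i$*. Count time zero as an entry into a band if $Y_0$ lies in it. Upcrossings and downcrossings of a level alternate, so
$$\mathbb E[\text{number of entries into band }i\text{ during }[0,r]]\le Cr(2^iN_1)^{0.95}.\tag{10}$$

**Step 4: the last large cluster.** Put $\delta=1/R$ and fix $t\in(\delta,r]$. Discard the following events:

* the exceptional events of (F1) for $N=N_1$ and $N=2N_2$;
* a downcrossing of $s_0$ during $[t-N_1^{-2},t]$;
* an entry into a band during $[t-\delta,t]$;
* an entry into a band during $[0,r]$ that is followed within time $\delta$ by a refresh of an edge touching the walker's cluster.

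By (F2), entries into bands occur at total rate at most $CN_2$. So the discarded events have total probability at most
$$Cr/N_1+1/N_1+CN_2\delta+CrN_2^2\delta\le Cr/N_1.$$
We split the rest of the event $\{X_t\in S_t^*\}$ into four cases.

*(i) $Y<s_0$ throughout $[0,t]$.* By (F1), $S_t$ meets $B(x_0,N_1^3)$. This has probability at most $CN_1^{3d}r^{-A}\le C/N_1$.

In the other cases, let $y^*$ be the last value at least $s_0$ taken by $Y$ on $[0,t]$.

*(ii) $y^*$ lies in some band $i$.* There is then an entry time $\sigma\le t-\delta$ into band $i$ with $Y<2N_2$ on $[\sigma,t]$. By (F1), $X_t\in S_t^*\cap B(X_\sigma,R/2)$.

Fix the environment. Consider any entry into band $i$, at a time $\sigma\le t-\delta$, after which no edge touching the walker's cluster $U$ refreshes for time $\delta$. The walk on $U$ has spectral gap at least $n/(2d|U|^2)$. Hence, given the path up to $\sigma$, every point has probability at most
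$$|U|^{-1}+e^{-N_2^2/(8d)}\le2/s_{i-1}$$
at time $\sigma+\delta$. By double stochasticity, the same bound holds at time $t$.

So this entry is followed by $X_t\in S_t^*\cap B(X_\sigma,R/2)$ with conditional probability at most $2v/s_{i-1}$. Sum over all such entries and average over the environment. By (10), case (ii) has probability at most
$$Cvr\sum_i(2^iN_1)^{-0.05}\le Cr^{-3}.$$

*(iii) $Y_t\ge s_j$.* By (9), this case has probability at most $\mathbb E\gamma_t$.

*(iv) $y^*\ge s_j$ and $Y_t<s_0$.* At the last downcrossing of $s_0$, at some time $u\le t-N_1^{-2}$, an edge of $\mathrm{Piv}_{s_0}(X_u,\eta_{u-})$ closes while $Y_{u-}\ge N_2$. By (F1), $X_u\in S_t^+$. We bound the expected number of times $u$ with these properties.

Let $\psi_u(y,\xi)=\mathbb P(y\in S_t^+\mid\eta_u=\xi)$. Over a time of at least $N_1^{-2}$, every transition probability of a single edge is at least $cN_1^{-2}$. Since $S_t^+$ is a function of $\eta_t$, it follows that
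$$\psi_u(y,\xi^e)\le CN_1^2\,\psi_u(y,\xi).$$
There are at most $N_1$ pivotal edges, each closing at rate at most one. By the Markov property and the compensation formula for jumps, the expected number of such times is at most
$$CN_1^3\int_0^t\mathbb E[1_{\{Y_u\ge N_2\}}\psi_u(X_u,\eta_u)]\,du=CN_1^3\int_0^t\mathbb P(Y_u\ge N_2,\ X_u\in S_t^+)\,du.$$
By (9), this is at most $C/N_1$.

Altogether, $\mathbb P(X_t\in S_t^*)\le Cr^{-3}+\mathbb E\gamma_t$ for $\delta<t\le r$. Integrating gives (8). The constants depend only on $d,p$, so the induction closes when $r_0$ is large. ∎

## 6. Proof of Proposition 8

We keep the time units of Section 5. Let $m$ be a large power of two, depending only on $d,p$, and let $L=(2m^2+1)^d+1$. We take $n$ large in terms of $m$.

**Step 1: the walk visits clusters of size $L$.** Suppose $Y<L$ throughout $[0,m/2]$. Then $w_t(X_t,\eta_t)=0$ on this interval, since $L\le\sqrt n$. Outside the exceptional event of (F1), the walk also stays in $B=B(x_0,L^3)$.

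Apply Lemma 5 on $[\kappa,m/2]$, multiplying by $n^d$ to pass from a uniform start to $x_0$. For large $m$, this gives
$$\mathbb P(Y<L\text{ on }[0,m/2])\le dm/L+|B|e^{-b(m/2-\kappa)}\le\tfrac12.$$
This bound is uniform in the initial state, so we may apply it from time $\kappa$. Once $Y\ge L$, it drops below $L$ at rate at most $L$, by (F2). Hence
$$\int_\kappa^m\mathbb P(Y_t\ge L)\,dt\ge\frac{1-e^{-L}}{2L}\ge\frac1{4L}.\tag{11}$$

**Step 2: these clusters usually meet $G$.** Let $\mathcal K(x,\xi)$ be the cluster of $x$ in the restriction of $\xi$ to $B(x,m^2)$. For $t\ge\kappa$ and the thinning $\omega$ of $\xi$, put
$$g_k(t,x,\xi)=\mathbb P\big(\exists y\in\mathcal K(x,\xi):|\mathcal C_\omega(y)|\ge k\ \big|\ \xi\big).$$
This depends only on the edges in $B(x,m^2+k)$. Consider the events
$$F^0_{t,x}=\{|\mathcal C_\xi(x)|\ge L,\ g_m<1/2\},\qquad F^k_{t,x}=\{g_k-g_{2k}>1/k\},$$
where $k$ runs over the powers of two with $m\le k<\sqrt n$. We take these events to be empty for $t<\kappa$.

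The event $\{k\le|\mathcal C_\omega(y)|<2k\}$ has the same probability as on $\mathbb Z^d$. By (P3) and Markov's inequality,
$$\nu_t(F^k_{t,x})\le CkLe^{-ck^{1/d}}.$$

For $F^0$ we use a standard half-space argument; a similar one appears in [9]. Reveal $(\xi,\omega)$ successively in the boxes $B(x,im)$, $0\le i\le m$. At stage $i<m$, if $x$ is $\xi$-connected within the current box to a boundary vertex, choose one such vertex $y_i$.

By (P4), with conditional probability at least $c$, there is a self-avoiding $\omega$-open path of $m$ edges from $y_i$ whose other vertices lie beyond a face containing $y_i$. This event is determined at stage $i+1$. When it occurs, $y_i\in\mathcal K(x,\xi)$ and $|\mathcal C_\omega(y_i)|\ge m$. If $|\mathcal C_\xi(x)|\ge L$, all $m$ trials take place. Therefore
$$\nu_t(F^0_{t,x})\le2(1-c)^m.$$

For large $m$, the family $F^0$ is thus $m^{3d}$-rare, and each family $F^k$ is $k^{3d}$-rare. By Proposition 10, the expected time in $[\kappa,m]$ during which any of these events occurs at $X_t$ is at most $3m^{-3d}\le1/(8L)$.

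If none of them occurs and $Y_t\ge L$, then telescoping gives $g_{\sqrt n}(t,X_t,\eta_t)\ge\frac12-\frac2m\ge\frac14$. Define
$$\Sigma_t=\{x:\mathbb P(\mathcal K(x,\eta_t)\cap G(\omega)\ne\emptyset\mid\eta_t)\ge1/4\}.$$
By (11),
$$\int_\kappa^m\mathbb P(X_t\in\Sigma_t)\,dt\ge\frac1{8L}.\tag{12}$$

**Step 3: conclusion.** By Lemma 4 and Markov's inequality, $\mathbb P(G^*(\omega)\ne G(\omega)\mid\eta_t)\le1/8$ outside an event of probability $o(1)$ as $n\to\infty$, uniformly in $t\ge\kappa$ and $\eta_0$.

When this holds, each $x\in\Sigma_t$ has a vertex $y(x)\in\mathcal K(x,\eta_t)$ with $w_t(y(x),\eta_t)\ge1/(8L)$. Each vertex equals $y(x)$ for at most $L$ choices of $x$. Applying (6) with $\ell=L$ and $\lambda_x$ the point mass at $y(x)$ gives
$$\varphi_t(\Sigma_t)\le16L^2\sum_z\varphi_t(z)w_t(z,\eta_t)+CL^{d+1}I_t.$$
Take expectations, integrate, and use (12):
$$\frac1{8L}\le16L^2\,\mathbb E\int_\kappa^mw_t(X_t,\eta_t)\,dt+o(1).$$
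This proves Proposition 8 with $c_1=1/(256L^3)$, and completes the proof of Theorem 1. ∎

## 7. Proof of Corollary 3

We return to the original time units. Let
$$\bar d(t)=\max_{x,\eta_0}\|\mathbb P_{x,\eta_0}(X_t\in\cdot)-\pi\|_{\rm TV}.$$
We first show that
$$\max\big(\tfrac12e^{-Ct/n^2},\ e^{-2d\mu t}-n^{-d}\big)\le\bar d(t)\le D(t).\tag{13}$$
The upper bound follows from convexity. For the second lower bound, start with all edges closed and require that no edge at $x$ refreshes by time $t$.

For the first lower bound, let $\chi$ be the lowest nonconstant Fourier character in the first coordinate. It satisfies $|\chi|=1$, $\pi(\chi)=0$ and $\mathcal E_\xi(\chi)\le C/n^2$ for every $\xi$. The stationary chain $(X,\eta)$ is reversible, so the spectral theorem and Jensen's inequality give $\mathbb E[\overline{\chi(X_0)}\chi(X_t)]\ge e^{-Ct/n^2}$. The left side is at most $2\bar d(t)$.

**(a)** Markov's inequality and a union bound give $\mathbb P_{\eta_0}(t_{\rm mix}(n^{-3d},\eta)>t)\le n^{4d}D(t)$. By Theorem 1, this is at most $n^{-d}$ for $t=C\tau\log n$. Conversely, if the probability is at most $n^{-d}$ for every $\eta_0$, then $\bar d(t)\le2n^{-d}$. By (13), this forces $t\ge c\tau\log n$.

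**(b)** The upper bounds follow from Theorem 1. The worst-case lower bound follows from (13). The stationary lower bound is the result of [10] quoted in the introduction.

**(c)** The upper bound is Theorem 2. For the lower bound, take $cn^d$ pairwise nonadjacent vertices. Independently, each is isolated throughout $[0,\log n/(4\mu)]$ with probability at least $(1-p)^{2d}n^{-d/2}$. With probability tending to one, some vertex is isolated for this long, and then $t_{\rm mix}(1/4,\eta)\ge\log n/(4\mu)$.

Next, in any environment, $h_u=P_{u,t}\chi$ satisfies $\int_0^t\mathcal E_{\eta_u}(h_u)du\le1/2$. Hence
$$|1-\pi(\bar\chi h_0)|\le\int_0^t\sqrt{\mathcal E_{\eta_u}(\chi)\mathcal E_{\eta_u}(h_u)}\,du\le C\sqrt t/n.$$
At $t=t_{\rm mix}(1/4,\eta)$ we have $\|h_0\|_\infty\le1/2$, so $t\ge cn^2$.

**(d)** The law of $(X_t,\eta_t)$ is within $D(t)$ of $\pi\otimes\nu_t$ in total variation, and $\nu_t$ is within $dn^de^{-\mu t}$ of its stationary law. This gives the upper bound.

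The lower bound $cn^2$ follows from (13). For the other lower bound, start with all edges closed. At time $\log n/(2\mu)$, the mean number of open edges is $dp\,n^{d-1/2}$ below its stationary mean, while both standard deviations are $O(n^{d/2})$. So the chain has not yet mixed.

**(e)** Until it exits the ball, the walk has the same law as the walk on a torus of side $n=\max(\lceil10r\rceil,n_0)$. By Theorem 1, from any state it exits within time $C(r^2+1/\mu)$ with probability at least $1/2$. Iterating gives the claim. ∎
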